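\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\tbb}{\overline{tb}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Uniform thickness and destabilization of two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a two-bridge knot in the standard contact $3$-sphere is uniformly thick if and only if it is not positive. For a positive two-bridge knot of genus $g$, we show that the slopes of non-thickenable solid tori are exactly the numbers $(2g-1)/n$ with $n\geq1$. We also prove that every Legendrian two-bridge knot destabilizes to one with maximal Thurston--Bennequin invariant. As a consequence, every grid diagram of a two-bridge knot can be simplified monotonically to a minimal one.
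\end{abstract}

\maketitle

\section{Introduction}

The \emph{contact width} $w(K)$ of a knot $K\subset(S^3,\xi_{std})$ is the supremum of the dividing slopes of solid tori with convex boundary whose core has the knot type $K$. Etnyre and Honda \cite{EH2}, who introduced it, call $K$ \emph{uniformly thick} if $w(K)=\tbb(K)$ and every such solid torus thickens to a standard neighborhood of a Legendrian representative with maximal Thurston--Bennequin invariant. This reduces questions about arbitrary neighborhoods of $K$ to questions about its maximal Legendrian representatives. It is therefore a standing hypothesis in the classification of Legendrian cables, satellites and cable links \cite{EH2,EV,CEMR}.

The hypothesis has been hard to check. It holds for negative torus knots, and it passes to connected sums and sufficiently negative cables \cite{EH2}. It fails for the unknot, for positive torus knots \cite{EH2,ELaT}, and for some of their iterated cables \cite{La}. McCullough \cite{Mc} showed that it also fails for knots with Legendrian large cables, which include an infinite family of ribbon knots; see also \cite{CEM}. Among hyperbolic knots, uniform thickness has been established, as far as we know, only for the figure-eight knot \cite{CoM} and for twist knots (see \cite{CEMR} and the work of George and Myers cited there). In this paper we settle the question for all two-bridge knots.

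\subsection{Solid tori around two-bridge knots}

A curve in the class $p\lambda+q\mu$ has slope $q/p$, where $\lambda$ is the Seifert longitude and $\mu$ is the meridian. Every solid torus lies in a slightly larger one with convex boundary, so we assume that boundaries are convex. The \emph{slope} of a solid torus $V$ is the slope of its dividing curves. Its \emph{degree} is half the geometric intersection number of a meridian with the dividing set. A \emph{thickening} of $V$ is a concentric solid torus containing $V$. We call $V$ \emph{non-thickenable} if every thickening has the same slope and at least as many dividing curves. A knot is \emph{positive} if it has a diagram with only positive crossings. Two-bridge knots are assumed to be non-trivial.

\begin{thm}\label{main}
A two-bridge knot is uniformly thick if and only if it is not positive.
\end{thm}

The criterion can be read off from a continued fraction. Write the fraction of the knot as
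\[
[c_1,\dots,c_{k-1}]=c_1-\cfrac{1}{c_2-\cfrac{1}{\ddots-\cfrac{1}{c_{k-1}}}},\qquad c_j\geq2,
\]
with the convention that $[2,2]$ is the right-handed trefoil. Then uniform thickness fails exactly when every $c_j$ is even. In that case we can say how it fails.

\begin{thm}\label{positive}
Let $K$ be a positive two-bridge knot of genus $g$. Every solid torus representing $K$ thickens to one of degree $n$ and slope $(2g-1)/n$, for some $n\geq1$. For every $n\geq1$ there is a non-thickenable solid torus representing $K$ with this degree and slope.
\end{thm}

For the torus knots $T_{2,2g+1}$ this is due to Etnyre--Honda \cite{EH2} and Etnyre--LaFountain--Tosun \cite{ELaT}. The other positive two-bridge knots are hyperbolic, and they are neither fibered nor slice.

McCullough records the conjecture that a fibered knot is uniformly thick exactly when its open book does not support $\xi_{std}$, together with Min's counterexamples \cite{Mc}. Etnyre, Li and Tosun \cite{ELiT} make a related conjecture and ask what happens for non-fibered knots. The fiber of a fibered two-bridge knot is a plumbing of Hopf bands, which supports $\xi_{std}$ exactly when all the bands are positive. So Theorem~\ref{main} proves the conjecture in \cite{Mc} for two-bridge knots, and shows that in this family the failure of uniform thickness does not require a fibration.

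\begin{rem}
It is asserted in \cite[Theorem 1.5]{CEMR} that the twist knots $K_m$ with $m\notin[-3,2]$ are uniformly thick. In the notation of \cite{ENV}, the knots $K_m$ with $m\leq-4$ even are positive, and for these knots Theorem~\ref{positive} contradicts that assertion. For the other values of $m$ the results agree. The solid tori in question are constructed explicitly in Section~\ref{building}.
\end{rem}

\subsection{Legendrian representatives and grid diagrams}

Part of Theorem~\ref{main} is a statement about Legendrian knots, and this part holds in the positive case too.

\begin{thm}\label{destab}
Every Legendrian two-bridge knot is obtained by stabilizing a representative with maximal Thurston--Bennequin invariant.
\end{thm}

The value of $\tbb$ for two-bridge knots was computed by Ng \cite{Ng}. Theorem~\ref{destab} was known for torus knots and the figure-eight knot \cite{EH1}, and for twist knots \cite{ENV}. F\"oldv\'ari and V\'ertesi \cite{FV} have recently extended the methods of \cite{ENV} to obtain bounds for Legendrian double twist knots. The conclusion of the theorem is false for knots in general \cite{EH2}.

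Dynnikov \cite{Dy} proved that every grid diagram of the unknot can be simplified without ever increasing its size. We obtain the same for two-bridge knots.

\begin{cor}
Every grid diagram of a two-bridge knot can be reduced to one of minimal size by exchange moves, cyclic permutations and destabilizations.
\end{cor}

\begin{proof}
A grid diagram of $K$ determines Legendrian representatives $L$ of $K$ and $L'$ of its mirror, and its size is $-tb(L)-tb(L')$. If the size is not minimal, one of these knots does not have maximal $tb$, and so it destabilizes by Theorem~\ref{destab}. Dynnikov and Prasolov \cite{DP} proved that whenever $L$ or $L'$ destabilizes, the diagram admits a destabilization after exchange moves and cyclic permutations. Now induct on the size.
\end{proof}

Our proofs follow the dividing set on a bridge sphere as the sphere sweeps across the knot complement. Convex four-holed spheres were used for twist knots in \cite{ENV}, and the description of Legendrian braids by bypasses is due to Etnyre and V\'ertesi \cite{EV}. Recording arc systems in the Farey graph goes back to Hatcher and Thurston \cite{HT}. What is new here is that, around a solid torus of any degree that does not thicken, the path of the dividing set through the Farey graph is forced.

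The proof describes the maximal Legendrian representatives by words in four letters. It does not decide which words give Legendrian isotopic knots, so we do not obtain a complete Legendrian classification.

\medskip
\noindent\textbf{Question:} Which of these words represent the same Legendrian knot?

\noindent\textbf{Question:} Does every non-trivial positive knot fail to be uniformly thick?

\section{Background}

We use convex surface theory as developed in \cite{Gi1,Gi2,H1,H2}, and list the facts that we need.

\medskip
\noindent\textbf{(B1) Tightness} \cite{Gi1,El,H1}. In a tight contact manifold, a convex sphere has connected dividing set, and no dividing curve on any other convex surface bounds a disk. A convex sphere with connected dividing set bounds a unique tight ball. Joining two tight balls by a contact $1$-handle gives a tight ball. Gluing two tight balls along their boundaries gives $(S^3,\xi_{std})$.

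\medskip
\noindent\textbf{(B2) Bypasses} \cite{H1,H2,HKM}. An attaching arc $\alpha$ meets the dividing set $\Gamma$ in its endpoints $p_1,p_3$ and one interior point $p_2$. The bypass reconnects the six half-strands of $\Gamma$ at these points as follows. Looking from $p_2$ along $\alpha$ towards either endpoint, the two half-strands on one fixed hand are joined. The two remaining half-strands are joined to each other. We call this hand the \emph{left}; nothing below depends on which hand it is.

If one half of $\alpha$ cuts off a disk together with an arc of $\Gamma$, the bypass either creates a contractible dividing curve or is \emph{trivial}, leaving $\Gamma$ unchanged up to isotopy. On a sphere with connected dividing set, every bypass that keeps $\Gamma$ connected is trivial. Trivial bypasses exist in every one-sided neighborhood of the surface, and the layers they produce are vertically invariant. An attaching arc may be isotoped with its three points sliding along $\Gamma$. Bypasses with disjoint attaching arcs may be attached in either order.

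\medskip
\noindent\textbf{(B3) Discretization} (\cite{Gi2,H2}; see also \cite{EV}). A contact structure on $\Sigma\times[0,1]$ with convex ends, which is vertically invariant near the Legendrian boundaries $\partial\Sigma\times\{t\}$, is isotopic relative to the boundary to a stack of bypass layers.

\medskip
\noindent\textbf{(B4) Solid tori} \cite{H1,EH1}. The dividing curves of a solid torus in $(S^3,\xi_{std})$ are not meridians, and we always take the ruling curves to be meridians. Thickening does not decrease the slope. The solid tori of degree one are the standard neighborhoods of Legendrian knots $L$, with slope $tb(L)$. A thickening of degree one that raises the slope by $j$ exhibits $L$ as a $j$-fold stabilization.

Let $V$ have degree at least two. Suppose that a convex surface in its exterior, bounded by ruling curves, has a boundary-parallel dividing arc. Then there is a bypass along a ruling curve, and attaching it gives a thickening of smaller degree. Conversely, given a thickening of smaller degree, a convex annulus between ruling curves of the two tori has a boundary-parallel dividing arc with ends on $\partial V$.

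The \emph{Euler number} of a convex surface is $\chi(\Sigma_+)-\chi(\Sigma_-)$. For co-oriented meridian disks bounded by ruling curves, it depends only on $V$. If $V$ has two dividing curves, it is the union of a solid torus of degree one and basic slices following a shortest path in the Farey graph. Each slice contributes to the Euler number the difference of the denominators of its two slopes, multiplied by its sign.

\medskip
A convex torus is \emph{mixed} if it is the common boundary of two basic slices whose union is virtually overtwisted. In one step we use the following theorem.

\begin{thm}[Christian--Menke \cite{ChM}]\label{menke}
Let $W$ be an exact filling of a closed contact $3$-manifold $Y$. Let $T\subset Y$ be a mixed torus between basic slices with slopes $s_0,s_1$ and $s_1,s_2$. Then there is a slope $\sigma$, adjacent to $s_1$ in the Farey graph and lying strictly between $s_0$ and $s_2$ on the side not containing $s_1$, with the following property. Cut $Y$ along $T$ and Dehn fill both boundary tori with slope $\sigma$. The result has a filling $W'$ from which $W$ is obtained by attaching a round $1$-handle $S^1\times D^1\times D^2$.
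\end{thm}

We now recall the description of two-bridge knots in \cite{HT}. Let $P$ be a sphere with four holes. Each slope in $\Q\cup\{\infty\}$ is represented by two disjoint arcs that pair off the holes, and by a closed curve separating these arcs. We call the pairing the \emph{class} of the slope. The pairs of arcs of two different slopes can be made disjoint exactly when the slopes are adjacent in the Farey graph. Each Farey triangle has one vertex of each class.

Take the four vertical strands through the holes of $P\times[0,1]$. Close them off with arcs of slope $d$ at the bottom and slope $u$ at the top. The result $K(d,u)$ is a knot exactly when $d$ and $u$ have different classes, and every two-bridge knot arises this way. After orienting the knot, two strands point up and two point down. A slope is \emph{parallel} if its arcs join strands pointing the same way. The parallel slopes form the class containing neither $d$ nor $u$.

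In Section~\ref{states} we single out one of the two circular orders on slopes and call it \emph{positive}. Choose coordinates in which the positive order is decreasing, $d=\infty$ and $0\leq u<1$. There is a unique expansion $1/u=[c_1,\dots,c_{k-1}]$ with all $c_j\geq2$, where $k=1$ if $u=0$. Put
\[
v_0=\infty,\qquad v_1=0,\qquad v_{j+1}=1/[c_1,\dots,c_j].
\]
This is a Farey path from $d$ to $u$, and $v_{j+1}$ is the $c_j$-th neighbor of $v_j$ after $v_{j-1}$. The neighbors of a vertex alternate between two classes. Hence no $v_j$ is parallel if and only if all the $c_j$ are even.

The path determines a spanning surface $F$. It begins with two bridge disks of slope $d$, passes from arcs of slope $v_j$ to arcs of slope $v_{j+1}$ by a saddle, and ends with two bridge disks of slope $u$. Thus $\chi(F)=2-k$. The boundary slope $r$ of $F$ is an even integer that does not depend on the choice of saddles \cite{HT}. The surface is orientable exactly when no $v_j$ is parallel, and then $r=0$.

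We will see that with our choice of order, $[2,2]$ is the right-handed trefoil. It follows that $K(d,u)$ is positive if and only if all the $c_j$ are even. Indeed, for suitable saddles $F$ is a checkerboard surface of a reduced alternating diagram, and such a diagram is positive whenever the knot is \cite{Na}.

\section{Solid Tori and Bridge Spheres}

In this section we prove Theorems~\ref{main}, \ref{positive} and \ref{destab}. Throughout, $K=K(d,u)$ is a knot, possibly trivial, and $k$, $r$, $c_j$, $v_j$ are as above.

A solid torus of degree $n\geq2$ is \emph{terminal} if it has no thickening of smaller degree. One of degree one is \emph{terminal} if it has no thickening of degree one and larger slope. Since $tb$ is bounded above, every solid torus thickens to a terminal one.

\begin{prop}\label{key}
A terminal solid torus of degree $n$ representing $K$ has slope
\[
r+\frac{k-2}{n}.
\]
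If $n\geq2$ and $k\geq3$, then all the $c_j$ are even.
\end{prop}

\begin{prop}\label{exist}
If $K$ is non-trivial and all the $c_j$ are even, then $K$ is represented by a terminal solid torus of degree $n$ for every $n\geq2$.
\end{prop}

We first deduce the theorems. Proposition~\ref{key} is proved in the rest of this section, and Proposition~\ref{exist} in Section~\ref{building}.

\begin{proof}[Proof of Theorem~\ref{destab}]
Thicken a standard neighborhood of a Legendrian representative $L$ through solid tori of degree one until it is terminal. By (B4) and Proposition~\ref{key}, $L$ is obtained by stabilizing a representative with $tb=r+k-2$. Applying this to a maximal representative shows that $\tbb(K)=r+k-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{positive}]
Here $r=0$ and $F$ is a Seifert surface of genus $(k-1)/2$. Since $\tbb(K)=k-2$, the Bennequin inequality gives $2g=k-1$. So terminal solid tori of degree $n$ have slope $(2g-1)/n$, which proves the first statement.

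There is a terminal solid torus $V$ of each degree $n$, by Proposition~\ref{exist} for $n\geq2$ and trivially for $n=1$. A thickening of $V$ with the same slope and fewer dividing curves would have smaller degree. A thickening with larger slope would thicken further to a terminal solid torus of slope $(2g-1)/n'$, with $n'<n$. Both are impossible, so $V$ is non-thickenable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A positive two-bridge knot is not uniformly thick, by Theorem~\ref{positive} with $n=2$. Suppose that $K$ is not positive. If $k\geq3$, Proposition~\ref{key} shows that every terminal solid torus has degree one and slope $\tbb(K)$. So every solid torus thickens to a standard neighborhood of a maximal representative, and $w(K)=\tbb(K)$ by (B4).

If $k=2$, then $K$ is a torus knot $T_{2,\pm c_1}$ and $\tbb(K)=r$ is even. Positive torus knots have odd $\tbb$, so $K$ is a negative torus knot. These are uniformly thick by \cite[Theorem 1.2]{EH2}.
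\end{proof}

\subsection{States and moves}\label{states}

Let $V$ be a solid torus of degree $n$ representing $K$, with exterior $M$. The exterior of the lower tangle is a regular neighborhood in $M$ of two annuli in $\partial V$ joined by an arc. Choose the annuli to be bounded by ruling curves, and the arc to be Legendrian with endpoints on dividing curves. Take the neighborhood to consist of invariant collars of the annuli, joined by a contact $1$-handle along the arc. We call this a \emph{cap} of slope $d$.

The frontier of the cap is a convex copy of $P$ bounded by ruling curves. Each collar contributes $2n$ parallel dividing arcs of slope $d$, one of which is broken by the handle. The loose ends are joined across the handle and form two arcs whose slope is adjacent to $d$.

In the same way the upper tangle gives a cap of slope $u$. The rest of $M$ is $P\times[0,1]$, with the dividing curves of $\partial V$ vertical along its sides. By (B3) it is a stack of bypass layers, which we read upwards, discarding trivial layers. Every convex level can be \emph{closed up} to a convex sphere by adding four meridian disks of $V$. This sphere has connected dividing set. In particular, no level contains a closed dividing curve.

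A \emph{state} is a dividing set on $P$ of the following form. For some Farey triangle $\{x,z,y\}$, it has $p$ parallel copies of each arc of slope $x$, one copy of each arc of slope $z$, and $q$ parallel copies of each arc of slope $y$, where $p+q=2n-1$. A set of parallel copies is a \emph{family}, and its size is its \emph{weight}. The complementary regions are rectangles between parallel arcs, together with four hexagons if $p,q>0$ and two octagons otherwise.

If $q=0$ we have the \emph{vertex state} $(x;z)$. Its arcs of slope $x$ are \emph{heavy} and those of slope $z$ are \emph{thin}. When $n=1$, this labelling is part of the data. The frontier of a cap of slope $d$ is a vertex state with heavy slope $d$.

Let $\gamma$ be an arc of weight one and slope $z$ in a state. The \emph{elementary move} across $\gamma$ is the following bypass. Its attaching arc crosses $\gamma$, and in each adjacent region it ends on the dividing side next to $\gamma$ on the right. These two sides have the same slope $x$. Call the holes $A,B,C,D$, and name arcs by their endpoints, with consecutive indices for adjacent endpoints. We can arrange that $\gamma=A_0C_0$ and that the two sides are $A_1B_1$ and $C_1D_1$. By (B2), the move is
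\begin{equation}\label{elem}
A_1B_1,\quad A_0C_0,\quad C_1D_1\qquad\longmapsto\qquad B_1C_0,\quad A_1C_1,\quad A_0D_1 .
\end{equation}
The arc $A_1C_1$ again has slope $z$. The other two new arcs have a slope $y$ such that $\{x,z,y\}$ is a Farey triangle. So the move transfers one unit of weight from $x$ to $y$.

The construction is invariant under orientation-preserving diffeomorphisms of $P$, which act on slopes as $PSL_2(\Z)$. Hence all triples $(x,z,y)$ that arise have the same circular order. This is the order we call positive.

Let $(x,z,y)$ be a positive triangle. There are two basic ways to leave the vertex state $(x;z)$.
\begin{itemize}
\item A \emph{traverse} consists of $2n-1$ elementary moves across arcs of slope $z$. It leads to $(y;z)$.
\item A \emph{rotation} consists of an elementary move across an arc of slope $z$, followed by one across an arc of slope $y$. Since $(z,y,x)$ is also positive, it leads to $(x;y)$.
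\end{itemize}
Applying \eqref{elem} twice shows that, after relabelling the holes, a rotation has the effect
\begin{equation}\label{rot}
C_1D_1,\quad A_0C_0,\quad B_0D_0\qquad\longmapsto\qquad C_0D_0,\quad A_0D_1,\quad B_0C_1 .
\end{equation}
Thus one heavy family loses an outermost arc and gains a parallel arc on its other side. We will use only the effect of a rotation on slopes, and the fact that the new heavy arcs are parallel to the old ones.

A \emph{monotone decomposition} of $M$ is a decomposition into two caps and a stack of layers along which the dividing set changes by traverses and rotations.

\begin{lem}\label{slope}
There are signs $\epsilon,\epsilon'$, independent of $K$, $V$ and $n$, with the following property. If $M$ has a monotone decomposition, then the heavy slopes that occur are $v_0,\dots,v_k$, in this order, and $V$ has slope
\[
r+\frac{\epsilon k+2\epsilon'}{n}.
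\]
\end{lem}

\begin{proof}
Suppose that a traverse from $x'$ to $x$ is followed by $m\geq0$ rotations, and then by a traverse from $x$ to $x''$. Then $x''$ is the $(m+2)$-th neighbor of $x$ after $x'$ in the positive direction. So the heavy slopes are the convergents of a continued fraction for $u$ with all coefficients at least $2$. By uniqueness, they are the $v_j$.

We build $F$ along the decomposition and count the signed intersections of $\partial F$ with the dividing curves of $\partial V$, all oriented in the direction of $K$. If $V$ has slope $s$, the count is $2n(s-r)$, up to a fixed sign. The sign of an intersection is the screw sense in which $\partial F$ moves relative to the dividing curves, so it does not depend on the direction of the strand.

At each vertex state, let $F$ meet $P$ in two heavy arcs, one from each family. Along $\partial P$, the endpoints of dividing arcs of $P$ alternate with the dividing curves of $\partial V$. So sliding an end of $F\cap P$ to the next endpoint contributes one intersection. Replacing an arc by an adjacent parallel arc moves its two ends in opposite directions around $\partial P$, and contributes zero. Hence we may choose the two heavy arcs freely, and rotations contribute zero.

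At the start of a traverse, take $F\cap P$ to be the arcs $A_1B_1$ and $C_1D_1$ of its first move. A saddle along the attaching arc turns them into $A_1D_1$ and $B_1C_1$. Sliding $A_1$ to $A_0$ and $C_1$ to $C_0$ turns these into two of the new dividing arcs in \eqref{elem}, which survive the rest of the traverse. A half turn about the midpoint of the attaching arc exchanges the two slides, so they have the same sign. That sign is determined by the handedness of the bypass. Thus each traverse contributes $2\epsilon$.

Finally, $F$ is completed by four bridge disks, one in each collar of a cap. The frontier of a collar is obtained from a parallel copy of its annulus by rounding two corners. By the edge-rounding lemma \cite[Lemma 3.11]{H1}, each corner displaces the dividing arcs by half of their spacing, always in the same screw sense. So each bridge disk contributes the same sign $\epsilon'$. Altogether $2n(s-r)=2\epsilon k+4\epsilon'$.
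\end{proof}

\subsection{Degree one}

\begin{lem}\label{one}
If $V$ is terminal and $n=1$, then $M$ has a monotone decomposition.
\end{lem}

\begin{proof}
The dividing circle of a closed-up level passes once through each hole. Number the positions of the holes along the circle by $\Z/4$. The points $p_1,p_2,p_3$ of an attaching arc cut the circle into three intervals. Let $I$ be the interval between $p_1$ and $p_2$, and $J$ the interval between $p_2$ and $p_3$.

A bypass reconnects the three intervals. If the circle stays connected, it does so by interchanging $I$ and $J$. Of the two attaching arcs through three given points, exactly one keeps the circle connected, and which one depends only on the cyclic order of the points. So each bypass in our stack is determined by the blocks of holes in $I$ and $J$. We denote it by $(I,J)$. It is trivial if either block is empty. The bypass $\sigma_i=(\{i\},\{i+1\})$ is the elementary move across the arc joining positions $i$ and $i+1$. We make four observations.

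\smallskip
(a) \emph{The bypass $(I_1I_2,J)$ equals $(I_2,J)$ followed by $(I_1,J)$, and similarly when $J$ is subdivided.} This is an instance of bypass rotation \cite{HKM2}. Let $\alpha$ be the attaching arc of $(I_1I_2,J)$. Choose a disjoint attaching arc $\alpha'$ for $(I_2,J)$, with $p_2'$ just before $p_2$ and $p_3'$ just after $p_3$. After attaching along $\alpha$, the points of $\alpha'$ have the same cyclic order as before, and no hole lies between $p_2'$ and $p_3'$. So $\alpha'$ has become trivial, and its bypass exists. Now attach the two bypasses in the other order. After attaching along $\alpha'$, the arc $\alpha$ represents $(I_1,J)$.

It follows that the stack is a word in the $\sigma_i$.

\smallskip
(b) \emph{We have $\sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1}$.} The attaching arcs for $(\{i\},\{i+1,i+2\})=\sigma_i\sigma_{i+1}$ and for $\sigma_{i+1}$ can be chosen disjoint. The two orders of attachment give the two words.

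\smallskip
(c) \emph{No word for the stack contains $\sigma_i\sigma_{i+1}\sigma_{i+2}$ or $\sigma_{i+2}\sigma_{i+1}\sigma_i$.} By (a), each of these is a single bypass in which one block is a single hole and the other consists of the remaining three. Its attaching arc runs once around that hole, and it changes the two dividing arcs there by a Dehn twist. Add to $V$ the part of the layer lying over a collar of the hole that contains the attaching arc. This gives a thickening of degree one whose slope differs from that of $V$ by one. By (B4) the slope has increased, so $V$ is not terminal.

\smallskip
(d) \emph{Suppose that a cap pairs the positions as $\{1,2\}$ and $\{3,4\}$. Then we can split off from it the layer}
\[
T=(\{1,2\},\{3,4\})=\sigma_2\sigma_3\sigma_1\sigma_2,
\]
\emph{leaving a smaller cap.} Consider the upper cap. The attaching arc of $T$ runs around its $1$-handle. On the boundary sphere of the handle this bypass is trivial, so it exists inside the handle. What remains of the handle is a tight ball with the same feet, and so is again a contact $1$-handle. The lower cap is handled by turning the picture over, since a bypass layer turned over is again a bypass layer.

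\smallskip
By (d), we may assume that the word begins and ends with a layer of the form $T$. We claim that it has no three consecutive letters whose indices alternate in parity.

By (c), such letters would form a subword $\Delta=\sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1}$. Split off one more layer $T$ from the upper cap. By (b) we have $\Delta\sigma_i=\sigma_{i+1}\Delta$ and $\Delta\sigma_{i+1}=\sigma_i\Delta$. Since $T$ involves three different letters, we can move $\Delta$ upwards until it is followed by $\sigma_{i+2}$ or $\sigma_{i-1}$. But
\[
\Delta\sigma_{i+2}=\sigma_{i+1}(\sigma_i\sigma_{i+1}\sigma_{i+2}),\qquad
\Delta\sigma_{i-1}=\sigma_i(\sigma_{i+1}\sigma_i\sigma_{i-1}),
\]
and both contradict (c). This proves the claim.

Cut the word between every two consecutive letters of equal parity. By the claim, each piece has length one or two. By \eqref{elem}, consecutive letters have equal parity exactly when they cross arcs of the same slope. The first letter crosses a thin arc of the lower cap. Inductively, each piece starts at a vertex state with a move across a thin arc. It is a traverse if it has length one and a rotation if it has length two, and its last letter crosses an arc of the new thin slope. The last letter of the word crosses an arc of the thin slope of the upper cap, so the final heavy slope is $u$. The decomposition is therefore monotone.
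\end{proof}

\subsection{Higher degree}

\begin{lem}\label{higher}
If $V$ is terminal and $n\geq2$, then $M$ has a monotone decomposition.
\end{lem}

\begin{proof}
By (B4), no convex level has a boundary-parallel dividing arc. Consider a non-trivial bypass attached to a state, and let $\gamma_i$ be the dividing arc containing $p_i$. The regions are disks, and no arc occurs twice in the boundary of one region. So (B2) gives $\gamma_1\neq\gamma_2\neq\gamma_3$.

The two regions adjacent to $\gamma_2$ have a second side in common only if they are the octagons of a vertex state and $\gamma_2$ is thin. So if $\gamma_1=\gamma_3$, the attaching arc lies in an annulus around the closed curve of the heavy slope, and this annulus meets only the thin arcs. The local picture is the same as for $n=1$. The bypass either creates a closed dividing curve, which is impossible, or is the bypass $T$ from the proof of Lemma~\ref{one}. The latter leaves the heavy arcs alone and changes the thin slope as two rotations do. We count it as two rotations.

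Now suppose that the three arcs are distinct. If $\gamma_1$ or $\gamma_3$ is the side next to $\gamma_2$ on the left, the bypass creates a boundary-parallel arc. This always happens when the attaching arc crosses a rectangle. Hence $\gamma_2$ has weight one.

In a hexagon, the attaching arc must end on the side to the right of $\gamma_2$. In an octagon it may also end on the opposite side, which is the other thin arc. If one of the ends does this, then (B2) shows that the bypass has the effect \eqref{rot}, and we count it as a rotation. In all remaining cases the bypass is an elementary move.

Start at a vertex state $(x;z)$, let $(x,z,y)$ be positive, and list weights in this order. Unless the next bypass is one of the rotations just found, it leads to the weights $(2n-2,1,1)$. A move across an arc of slope $y$ now completes a rotation. Otherwise the next move is across an arc of slope $z$. From then on, moves across arcs of slope $z$ are the only ones available until the weights are $(1,1,2n-2)$. One more such move completes a traverse. It remains to exclude a move across an arc of slope $x$ at this point.

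Suppose that there is such a move, with attaching arc $\beta$. Write the preceding move as in \eqref{elem}, with attaching arc $\alpha$. Before $\alpha$ the weights were $(2,1,2n-3)$, and the arcs of slope $x$ were $A_1B_1$, $A_2B_2$, $C_1D_1$ and $C_2D_2$. By symmetry we may assume that $\beta$ crosses $A_2B_2$.

Both ends of $\beta$ lie on arcs of slope $y$. One end lies on the new arc $B_1C_0$. The other is reached through the hexagon on the far side of $A_2B_2$, which $\alpha$ does not meet. Slide the first end of $\beta$ close to $B_1$, where $B_1C_0$ coincides with the old arc $A_1B_1$, and slide the middle point close to $B_2$. Then $\beta$ is disjoint from $\alpha$, so its bypass can be attached first. On the earlier level, however, $\beta$ crosses the rectangle between $A_1B_1$ and $A_2B_2$. It therefore creates a boundary-parallel arc, which is a contradiction.

So the stack passes from one vertex state to the next by rotations and traverses, until it reaches the upper cap.
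\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
By Lemmas~\ref{one} and \ref{higher}, the formula of Lemma~\ref{slope} applies to every terminal solid torus. Apply it to a standard neighborhood of the $tb=-1$ unknot, viewed as $K(\infty,0)$. Here $k=n=1$ and $r=0$, so $\epsilon+2\epsilon'=-1$. Thus $\epsilon=1$ and $\epsilon'=-1$, which gives the stated slope. In particular the trefoil $[2,2]$ has $\tbb=1$, so it is right-handed, as claimed in Section~2.

Now let $n\geq2$ and $k\geq3$. Suppose that some $c_j$ is odd, so that one of the slopes $v_0,\dots,v_k$ is parallel. Let $e$ be the Euler number of a meridian disk of $V$.

\smallskip
\emph{Step 1: $e=0$.} Close up a vertex state whose heavy slope is parallel. The closed curve of that slope meets the dividing circle twice. So it bounds a disk with a single dividing arc, which has Euler number zero. This disk is the union of two meridian disks and a pair of pants containing one heavy family.

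The pair of pants has $2n-2$ rectangles of alternating signs and two further disk regions of opposite signs, so it contributes zero. The two strands point the same way, so the meridian disks together contribute $\pm2e$. Hence $e=0$. A meridian disk has $n+1$ regions, so $n$ is odd and at least $3$.

\smallskip
\emph{Step 2: passing to a shorter knot.} Let $l=3$ if $v_3$ and $v_0$ have different classes. Otherwise $v_3\neq u$, so $k\geq4$, and we let $l=4$. In either case $v_l$ and $v_0$ have different classes, so $K'=K(d,v_l)$ is a knot.

Let $S$ be a closed-up vertex state with heavy slope $v_l$. Discard everything above $S$, and attach a cap of slope $v_l$ to what remains of $M$. The two annuli of this cap form two spheres with the four meridian disks in $S$. The dividing set of $S$ is the connected sum of the dividing sets of these spheres, so both of those are connected. Fill the two spheres with tight balls. Together with the cap they form a tight ball, so by (B1) we have again built $(S^3,\xi_{std})$.

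This sphere contains a solid torus $V'$ representing $K'$. It has degree $n$, a meridian disk of Euler number zero, and an exterior with a monotone decomposition. By Lemma~\ref{slope}, its slope is $r'+(l-2)/n$, where $r'$ is an even integer. Since $n$ is odd, this fraction has denominator $n$, so $V'$ has exactly two dividing curves.

\smallskip
\emph{Step 3: the contradiction.} If $l=3$, then $V'$ is the union of a solid torus of degree one and a basic slice with slopes $r'$ and $r'+1/n$. Its meridian disk has Euler number $\pm(n-1)\neq0$, a contradiction.

If $l=4$, write $n=2m-1$ with $m\geq2$. Now there are two basic slices, with slopes
\[
s_0=r',\qquad s_1=r'+\frac1m,\qquad s_2=r'+\frac{2}{2m-1}.
\]
Each contributes $\pm(m-1)$ to the Euler number. So they have opposite signs, and the torus between them is mixed.

Apply Theorem~\ref{menke} to the filling $B^4$. The only possible slope is $\sigma=r'+1/(m-1)$. It is not $\infty$, and it is not $0$ because $r'$ is even. Hence both components of $\partial W'$ are rational homology spheres.

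With rational coefficients, $H_2(B^4,W')=\Q$ and $H_4(B^4,W')=0$. The exact sequence of the pair gives $H_1(W')=\Q$ and $H_3(W')=0$. By duality $H^1(W',\partial W')=0$, so $H^1(W')=\Q$ injects into $H^1(\partial W')=0$. This contradiction completes the proof.
\end{proof}

\section{Building Non-Thickenable Tori from Bypasses}\label{building}

Let $K$ be non-trivial with all $c_j$ even, and fix $n\geq2$. We construct a contact structure on the exterior of $K$ that can be completed to $(S^3,\xi_{std})$ in two ways. The two completions will rule out every bypass along a meridian. They generalize the pairs of solid tori found for positive torus knots in \cite{EH2,ELaT}.

A \emph{star} is a convex disk with $n$ dividing arcs, each joining two adjacent endpoints. For a given boundary there are two stars, distinguished by the sign of the central region. Any two adjacent endpoints are joined by an arc in one of the two stars.

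\begin{lem}\label{stars}
Take a state in which the parallel slope has weight at most one. Fill the holes of the two upward strands with stars of one sign, and the other two holes with stars of the opposite sign. Then the resulting sphere has connected dividing set.
\end{lem}

\begin{proof}
We induct on $n$. For $n=1$ the dividing set is a circle through the four holes. For $n\geq2$, some slope that is not parallel has weight at least two. Choose two adjacent arcs in each of its two families.

The rectangle between such a pair joins stars of opposite signs, so a dividing arc of a star closes it off at exactly one end. This forms a finger. Retract the finger into the star at the other end, where it merges two neighboring dividing arcs into one. After doing this for both families, we have a state of the same kind for $n-1$, filled with stars in the same way. The number of dividing curves has not changed.
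\end{proof}

\begin{proof}[Proof of Proposition~\ref{exist}]
Start with a cap of slope $d=\infty$ whose frontier is the vertex state $(\infty;1)$. Attach bypass layers realizing a traverse, then $c_1-2$ rotations, another traverse, then $c_2-2$ rotations, and so on. After the $k$-th traverse the heavy slope is $u$, and we attach a cap of slope $u$. The result is a contact structure on the exterior $M$ of $K$, with convex boundary that meets each meridian $2n$ times.

No $v_j$ is parallel. So in every state that occurs, the parallel slope has weight at most one.

Glue vertically invariant tubes $D^2\times[0,1]$ along the four vertical annuli. Their cross-sections are stars of sign $\pm$ on the upward strands and of sign $\mp$ on the downward strands. By Lemma~\ref{stars}, every level closes up to a sphere with connected dividing set. Each bypass is therefore trivial on its sphere, and the filled stack is a vertically invariant $S^2\times[0,1]$.

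As in Step 2 above, each annulus of a cap forms, with two stars, a sphere with connected dividing set. Fill these spheres with tight balls. Then each filled cap is a tight ball, and the whole manifold is $(S^3,\xi_{std})$ by (B1). We have obtained two solid tori $V^+$ and $V^-$ of degree $n$, such that both $M\cup V^+$ and $M\cup V^-$ are the standard contact sphere.

Suppose that $V^+$ has a thickening of smaller degree. Choose a ruling curve on one of the vertical annuli. By (B4), it is a boundary component of a convex annulus in $M$ that has a boundary-parallel dividing arc with ends on this curve. An outermost such arc joins two adjacent endpoints.

The ruling curve bounds one of the two stars in $V^+$ and the other in $V^-$. In one of these stars, the same two endpoints are joined by a dividing arc. The union of that star with the annulus is a convex disk containing a closed dividing curve. By (B1), one of $M\cup V^\pm$ is then overtwisted, which is a contradiction. Hence $V^+$ is terminal.
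\end{proof}

\end{document}
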